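# LINEAR GROWTH OF AN INFECTION WHICH STOPS ITS CARRIERS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Kesten–Sidoravicius model for an infection in a Poisson gas of random walks of density $\mu$, in the case where infected particles do not move. This case, multi-particle diffusion limited aggregation (DLA), is the only choice of jump rates for which it is still unknown whether the infection spreads linearly.

We show that the answer is governed by the density of ordinary DLA. Let $\rho_d^*$ be the largest density which Laplacian growth can produce in $\mathbb Z^d$. If $\mu>\rho_d^*$, then at time $t$ the infection has come within distance $(\log t)^3$ of every site of a linearly growing cube. Hence Eldan's conjecture, that growth is linear at every density when $d\ge2$, follows if Laplacian growth cannot have positive density. We do not prove that it cannot.

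On a cylinder $\mathbb Z\times G$, with $G$ any finite connected graph, we solve the problem unconditionally away from the critical point. The critical value of $\mu$ equals the density of ordinary DLA on that cylinder. Above it the growth is linear. Below it the height divided by $\sqrt t$ converges almost surely to an explicit constant.

## 1. Introduction.

In the model of Kesten and Sidoravicius [8], healthy $A$-particles start from a Poisson field and perform independent random walks with jump rate $D_A$. An $A$-particle which meets an infected $B$-particle becomes a $B$-particle, and jumps at rate $D_B$ from then on. The basic question is whether the infected region grows linearly in time. It does when $D_A=D_B$ [8, 9] and when $D_A=0$ [1, 13]. Dauvergne and Sly [4] proved that it does for all positive $D_A$ and $D_B$. This paper is about the remaining case, $D_B=0$.

In this case infection has to take place just before the meeting, since otherwise all $B$-particles would share one site. Start with i.i.d. mean-$\mu$ Poisson numbers of $A$-particles on $\mathbb Z^d$, each of which crosses each adjacent edge at rate 1. Let $B(t)$ be the set of infected sites, with $B(0)=\{\mathbf 0\}$. When an $A$-particle at $z$ attempts to jump into $B(t)$, the jump is suppressed and $z$ is added to $B(t)$. All particles on $B(t)$ are of type $B$ and never move again.

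For $d=1$ the growth is of order $\sqrt t$ if $\mu<1$ [10], linear if $\mu>1$ [15], and of order $t^{2/3}$ if $\mu=1$ [7]. For $d\ge2$, Sly [15] showed that the diameter grows linearly if $\mu>5/6$. Sidoravicius and Stauffer [14] treated a version with exclusion at density close to 1; see [3, 12] for recent variants. A conjecture of Eldan, recorded in [4], asserts linear growth for every $\mu>0$ when $d\ge 2$. In the physics literature this behavior is attributed to the fractal structure of the DLA clusters of Witten and Sander [17]; see [16]. We make that connection rigorous.

Let $Q$ be a cube in $\mathbb Z^d$. By a *Laplacian growth in $Q$* we mean an increasing process of subsets of $\mathbb Z^d$, adapted to some filtration, in which each vacant site $z\in Q$ is added at rate

$$f_t(z)\times(\text{number of occupied neighbors of }z).$$

Here $f_t$ may be any predictable nonnegative function which vanishes on the occupied sites and is harmonic at the vacant sites of $Q$. The initial set and the growth outside $Q$ are arbitrary. Ordinary DLA, run in continuous time from any initial cluster, is a Laplacian growth in every cube.

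Let $m(r)$ be the supremum, over all Laplacian growths in a cube of $r^d$ sites, of the expected number of sites ever added in that cube. Put

$$\rho_d^*=\inf_{r\ge1}\frac{m(r)}{r^d}\le 1. \tag{1.1}$$

Write $\mathcal C(r)=[-r,r]^d\cap\mathbb Z^d$. A comparison with Richardson's model shows that a.s. $B(t)\subset\mathcal C(C_1t)$ eventually. Our first theorem gives a matching lower bound in all directions.

THEOREM 1. *Let $d\ge2$ and $\mu>\rho_d^*$. There is a constant $C_2>0$ such that for every $K$ and all large $t$,*

$$P\{\operatorname{dist}(x,B(t))>(\log t)^3\text{ for some }x\in\mathcal C(C_2t)\}\le t^{-K}. \tag{1.2}$$

*In particular, if $\rho_d^*=0$, then a.s. $B(t)$ grows linearly for every $\mu>0$.*

The next two theorems show that a criterion of this kind is sharp. Let $G$ be a connected graph with $N<\infty$ vertices. Consider the same model on the cylinder $\mathbb Z\times G$, and write $h(z)$ for the first coordinate of $z$. We start from $B(0)=\{h\le0\}$ and let $H(t)=\max_{B(t)}h$.

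In ordinary DLA on this cylinder, walkers are released one at a time from a uniform site of a layer above the cluster. Each is added to the cluster at the site from which it first attempts to jump into it. By a renewal argument (see Section 5), the limit

$$\rho(G)=\lim_{n\to\infty}\frac{n}{N\times(\text{height after }n\text{ walkers})}\in(0,1] \tag{1.3}$$

exists a.s. and is nonrandom.

THEOREM 2. *If $\mu>\rho(G)$, then there is a constant $C_3>0$ such that a.s. $H(t)\ge C_3t$ eventually.*

THEOREM 3. *If $\mu<\rho(G)$, then a.s. $H(t)/\sqrt t\to\alpha$, where $\alpha>0$ is the unique solution of*

$$\int_0^\infty e^{-y-y^2/\alpha^2}\,dy=\frac{\mu}{\rho(G)}. \tag{1.4}$$

REMARK 1. When $G$ is a single point, $\rho(G)=1$ and we recover the one-dimensional threshold of [10, 15]. For tori, Theorems 2 and 3 give an equivalence. Every $\mu>0$ yields linear growth on all sufficiently wide cylinders $\mathbb Z\times(\mathbb Z/k\mathbb Z)^{d-1}$ if and only if the density of DLA on these cylinders tends to 0 as $k\to\infty$. The density of DLA on cylinders was studied by Benjamini and Yadin [2].

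REMARK 2. We fall short of Eldan's conjecture itself. We expect that $\rho_d^*=0$ for $d\ge2$, but as far as we know it is open even whether the ordinary DLA cluster has density zero. Theorem 1 applies unconditionally for $\mu>1$, and we make no numerical estimate of $\rho_d^*$. We also do not prove that an asymptotic speed or a limit shape exists. For $d\ge2$ this remains open whenever $0<D_A\ne D_B$.

*Some heuristics.* A flat absorbing front which has moved at a small speed $s$ receives $\mu s$ particles per unit area and unit time. These particles arrive rarely, so they attach as in ordinary DLA. If DLA stores at most $\rho$ particles per unit volume, the front must now move at speed at least $\mu s/\rho$. For $\mu>\rho$, small speeds are therefore unstable.

The idea of feeding a bound on the past speed back into the density at the front is due to Sly [15], who then estimates the attachment rates near the leading site directly. We instead count all particles absorbed in a large slab around the leading site. The difficulty is that the front need not be flat. Particles may be absorbed far behind the leading site, where they do not help it.

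This is resolved by a dichotomy. Call the infected set flat at scale $b$ if a walk started a distance of order $b$ ahead of the leading site is unlikely to get a distance $b$ behind it. Every scale which is not flat adds a fixed multiple of $s$ to the density next to the leading site. So if many scales are not flat, that site advances quickly. If one scale is flat, then almost all the flux at that scale is absorbed in a thin slab, and the bound on the density of Laplacian growth pushes the front forward. Thus we never need to know the actual shape of the front.

Section 2 describes the conditional density of the $A$-particles. The dichotomy is carried out in Section 3. In Section 4 a multiscale recursion, in the spirit of [8], converts it into Theorem 1. Theorems 2 and 3 are proved in Sections 5 and 6.

## 2. The conditional density of the $A$-particles.

In this section the graph is $\mathbb Z^d$ or a cylinder. The letters $c$ and $C$ denote positive finite constants which may change from line to line. $S$ is a random walk which crosses each adjacent edge at rate 1, and $\Delta f(z)=\sum_{y\sim z}[f(y)-f(z)]$ is its generator. We write $n(z,t)$ for the number of neighbors of $z$ in $B(t)$, and $\{\mathcal F_t\}$ for the filtration of $B$.

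Holding the trajectory of $B$ fixed, define

$$u(z,t)=P_z\{S_a\notin B(t-a)\text{ for all }0\le a\le t\}. \tag{2.1}$$

Then $u=0$ on $B(t)$ and $\partial_tu=\Delta u$ off $B(t)$. By reversibility, $u(\cdot,t)$ is also the density at time $t$ of walkers which start with density 1 and are killed on $B$. The following representation is the one used in [15]; see also [4].

LEMMA 1. *Given $\mathcal F_t$, the $A$-particles at time $t$ form a Poisson field with intensity $\mu u(\cdot,t)$. Consequently a site $z\notin B(t)$ is added at rate $\mu n(z,t)u(z,t)$.*

PROOF. Give each particle the path $\pi$ which it would follow if it were never infected. It is infected by time $t$ exactly when $\pi(a)\in B(a)$ for some $a\le t$. The history of $B$ up to time $t$ is determined by these particles alone. Their paths therefore range over a stopping set for the Poisson process of paths, and the other paths form a Poisson process with the restricted intensity. Time reversal gives (2.1). $\square$

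LEMMA 2. *The function $u(z,t)$ is nonincreasing in $t$. For $z\notin B(t)$ and $y\sim z$,*

$$\Delta u(z,t)\le0\qquad\text{and}\qquad u(y,t)\le\deg(z)\,u(z,t). \tag{2.2}$$

PROOF. The event in (2.1) shrinks as $t$ increases, because $B$ is increasing. So the right derivative $\partial_tu=\Delta u$ is nonpositive. The second inequality follows from the first, since $u\ge0$. $\square$

The next lemma says that in any fixed region the growth soon becomes Laplacian.

LEMMA 3. *Let $D$ be a finite connected set, let $\varepsilon>0$, and let $\tau$ be a finite stopping time with $B(\tau)\cap D\neq\varnothing$. Put*

$$\tau'=\inf\Big\{t\ge\tau:\mu\sum_{z\in D}u(z,t)\le\varepsilon\Big\}.$$

(a) *$E\{\tau'-\tau\mid\mathcal F_\tau\}$ is bounded by a constant depending only on $|D|$, $\varepsilon$, $\mu$ and the graph.*

(b) *With additional randomization, the additions in $D$ after $\tau'$ can be labeled ordinary or exceptional so that the following holds. Ordinary additions of $z$ occur at rate $n(z,t)f_t(z)$, where $f_t\ge0$ vanishes on $B(t)$ and is harmonic on $D\setminus B(t)$. Given $\mathcal F_{\tau'}$, the expected number of exceptional additions is at most $\varepsilon$.*

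PROOF. Before $\tau'$ some site of $D$ has $\mu u>\varepsilon/|D|$. Follow a shortest path in $D$ from this site to $B(t)$ and apply (2.2). We find a vacant site of $D$, adjacent to $B(t)$, at which $u\ge c$. So additions in $D$ occur at a rate bounded below until $\tau'$. There are at most $|D|$ of them, and this proves (a).

For (b), let $f_t$ be harmonic on $D\setminus B(t)$ and equal to $\mu u(\cdot,t)$ elsewhere. By (2.2), $g=\mu u-f_t\ge0$. Label an addition of $z$ exceptional with probability $g(z)/(\mu u(z))$. Since $g$ vanishes off $D\setminus B(t)$, the total rate of exceptional additions is

$$\sum_{z\in D\setminus B(t)}n(z,t)g(z)\le-\sum_{z\in D\setminus B(t)}\Delta g(z)=-\mu\sum_{z\in D\setminus B(t)}\partial_tu(z,t).$$

By Lemma 2 the integral of the right-hand side over $[\tau',\infty)$ is at most $\varepsilon$. $\square$

On $\mathbb Z^d$, the process run from $\tau'$ and stopped just before the first exceptional addition is a Laplacian growth in every cube contained in $D$. So for any $k$ cubes of $r^d$ sites in $D$,

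$$E\{\text{number of sites added in these cubes after }\tau'\mid\mathcal F_{\tau'}\}\le k\,[m(r)+\varepsilon r^d]. \tag{2.3}$$

## 3. The speed of the leading site.

In this section the graph is $\mathbb Z^d$ with $d\ge2$, and $|\cdot|$ is the Euclidean norm. Let $h:\mathbb Z^d\to\mathbb R$ be a function which changes by at most 1 along each edge. Put $H(t)=\max_{B(t)}h$, and let $z^*=z^*(t)$ be a maximizer, chosen by a fixed rule. Let $c_0=1/(8\sqrt d)$.

We call a time $t$ *$(s,L)$-regular* if

$$u(z,t)\ge s\,[h(z)-H(t)]\qquad\text{whenever }0\le h(z)-H(t)\le L, \tag{3.1}$$

and if for some unit vector $v$,

$$|h(z)-H(t)-v\cdot(z-z^*)|\le c_0\qquad\text{whenever }|z-z^*|\le L. \tag{3.2}$$

PROPOSITION 4. *Let $\rho'>\rho_d^*$. There are constants $M$, $L$ and $s_0>0$, not depending on $h$, with the following property. Let $s\le s_0$ and let $\tau$ be a finite stopping time. Let $\tau^+$ be the first time $t\ge\tau$ which is not $(s,L)$-regular or has $H(t)\ge H(\tau)+M$. Then*

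$$E\{\tau^+-\tau\mid\mathcal F_\tau\}\le\frac{\rho'M}{\mu s}. \tag{3.3}$$

We need a random walk estimate. If $S$ starts at distance $x$ from a hyperplane and $R\ge1$, then

$$P\{S\text{ moves a distance }R\text{ before it reaches or crosses the hyperplane}\}\le C\,\frac{x+1}{R}, \tag{3.4}$$

where $C$ depends only on $d$. To see this, assume $x<R$ and let $T$ be the time at which the signed distance to the hyperplane leaves $(0,R)$. Optional stopping for this distance and its square shows that the exit is at the upper end with probability at most $(x+1)/R$, and that $ET\le C(x+1)R$. Finally, $P\{\max_{t\le T}|S_t-S_0|\ge R\}\le 2d\,ET/R^2$.

PROOF OF PROPOSITION 4. Choose $\rho''<\rho'$, an integer $r$ and $\varepsilon>0$ such that $m(r)r^{-d}+\varepsilon<\rho''$. We shall choose large numbers $q$, $b_0$ and $J$, in this order. Put

$$\kappa=3q^4,\qquad b_j=(4\kappa)^jb_0\quad(1\le j\le J),\qquad L=4\kappa b_J.$$

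In terms of the form $C/q$, the constant $C$ depends only on $d$.

At a regular time, move the origin to $z^*$. Write $\hat h(z)=v\cdot z$ and $z_\perp=z-\hat h(z)v$. By (3.2), all infected sites within distance $L$ have $\hat h\le c_0$. Let $p_b(z)$ be the probability that $S$, started at $z$, enters $\{\hat h\le-b\}$ without having hit the current infected set or left the ball $\{|z|\le2\kappa b\}$. We say that the infected set is *flat at scale $b$* if

$$p_b\le1/q\quad\text{on}\quad U_b:=\{z:\hat h(z)\ge b,\ |z|\le\kappa b\}.$$

*Step 1. None of the scales $b_1,\dots,b_J$ is flat.* Let $z_1$ be a neighbor of the origin with $\hat h(z_1)\ge d^{-1/2}$, and start $S$ at $z_1$. Let $T$ be the first time it hits the infected set or leaves the ball of radius $L-2$. By (2.2), (3.1), (3.2) and the martingale property of $\hat h(S)$,

$$u(z_1)\ge sE\{(\hat h(S_T)-1)^+\}\ge s\,[E\{\hat h(S_T)^-\}-1], \tag{3.5}$$

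where $x^-=\max(-x,0)$.

Let $\mathcal E_j$ be the following event. First $S$ enters $U_{b_j}$, before it enters $\{\hat h\le c_0\}$ or leaves the ball of radius $\kappa b_j$. From there it realizes the event which defines $p_{b_j}$.

By optional stopping, $S$ reaches $\{\hat h\ge b_j\}$ before $\{\hat h\le c_0\}$ with probability at least $(d^{-1/2}-c_0)/(b_j+1)$. By (3.4), the first part of $\mathcal E_j$ therefore has probability at least $c/b_j$, once $q$ is large.

The function $p_{b_j}$ is nonnegative and harmonic on $\{\hat h>c_0,\ |z|\le2\kappa b_j\}$, and it exceeds $1/q$ somewhere on $U_{b_j}$. Apply Harnack's inequality for nonnegative discrete harmonic functions ([11], Section 6.3) along a chain of balls of radius $b_j/4$. This shows that $p_{b_j}$ is bounded below on all of $U_{b_j}$. Thus

$$P\{\mathcal E_j\}\ge c(q)/b_j,$$

with $c(q)>0$ independent of $j$, $J$ and $v$.

On $\mathcal E_j$, the maximum of $\hat h(S)$ before the first entrance to $\{\hat h\le c_0\}$ lies in $[b_j,2\kappa b_j]$. The events $\mathcal E_j$ are therefore disjoint. On $\mathcal E_j$ the submartingale $\hat h(S)^-$ reaches $b_j$ before time $T$. Consequently

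$$E\{\hat h(S_T)^-\}\ge\sum_{j=1}^Jb_jP\{\mathcal E_j\}\ge Jc(q).$$

We take $J$ so large that (3.5) gives $u(z_1)\ge2\sqrt d\,s/\rho''$. The site $z_1$ is added at rate at least $\mu u(z_1)$, and its addition raises $H$ by at least $1/(2\sqrt d)$. Hence

$$H\text{ has drift at least }\mu s/\rho''\text{ at any regular time at which no scale is flat}. \tag{3.6}$$

*Step 2. Some scale $b=b_j$ is flat.* Let this be the case at a regular stopping time $t_0\in[\tau,\tau^+)$. Put $\ell=qb$. We define a *stage* which starts at $t_0$ and ends when $H$ has increased by $\ell$, or at $\tau^+$ if that comes first. The origin and $\hat h$ are kept fixed during the stage. We claim that for small $s$,

$$E\{\text{duration of the stage}\mid\mathcal F_{t_0}\}\le\frac{\rho''\ell}{\mu s}. \tag{3.7}$$

Consider the sets

$$\begin{aligned}
W&=\{-b<\hat h\le q^4b,\ |z_\perp|\le(q^4+q^3)b\},\\
\Sigma&=\{q^2b<\hat h\le(q^2+1)b,\ |z_\perp|\le q^4b\},\\
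\Pi&=\{z\in W:\hat h(z)\le\ell+2\}.
\end{aligned}$$

During the stage $\Sigma$ is vacant, and every addition in $W$ takes place in $\Pi$.

We first bound the rate of these additions from below. Fix a time $t$ in the stage. Let $\Gamma$ be the Green function of $S$ killed on leaving $W\setminus B(t)$, and put $\phi(z)=\sum_{y\in\Sigma}\Gamma(z,y)$. The function

$$F(x)=\int_{-b-1}^x\min\{b+2,\ (q^2b+b+1-y)^+\}\,dy$$

is concave, and nonnegative for $x\ge-b-1$. We have $\Delta F(\hat h)\le0$ everywhere and $\Delta F(\hat h)=-1$ on $\Sigma$. Therefore

$$\phi\le\max F\le(b+2)(q^2b+2b+2).$$

On the other hand, (3.1) gives $u\ge s(q^2b-\ell-1)$ on $\Sigma$. The function $\phi$ is harmonic on $W\setminus(B(t)\cup\Sigma)$ and vanishes off $W\setminus B(t)$. By (2.2) and the maximum principle, if $b_0\ge q$,

$$u\ge(1-C/q)\,\frac sb\,\phi\qquad\text{everywhere}. \tag{3.8}$$

Since $\Gamma$ is symmetric,

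$$\sum_{z}n(z,t)\phi(z)=\sum_{y\in\Sigma}P_y\{S\text{ leaves }W\setminus B(t)\text{ by a jump into }B(t)\}.$$

If the event on the right fails, then one of two things happens. Either $S$ moves a distance $q^3b$ before it enters $\{\hat h\le-b\}$, or it realizes the event which defines $p_b(y)$ at time $t_0$. The first has probability at most $C/q$ by (3.4). The second has probability at most $1/q$, because $\Sigma\subset U_b$. By (3.8) and Lemma 1, additions in $\Pi$ thus occur at rate at least

$$(1-C/q)\,\mu s\,|\Sigma|/b \tag{3.9}$$

throughout the stage.

Next we bound their number. Apply Lemma 3 at time $t_0$ with $D=\{|z|\le2\kappa b\}$. Tile $\mathbb Z^d$ by cubes of $r^d$ sites, and let $k$ of these cubes meet $\Pi$. Compare the volumes of $\Pi$ and $\Sigma$. For $b_0$ large, uniformly in $v$, these $k$ cubes lie in $D$ and

$$kr^d\le(1+C/q)\,\ell\,|\Sigma|/b.$$

By Lemma 3(a), (2.3) and (3.9), the expected duration of the stage is at most

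$$C'+(1+C/q)\,[m(r)r^{-d}+\varepsilon]\,\frac{\ell}{\mu s},$$

where $C'$ does not depend on $s$. For $q$ large, and then $s_0$ small, this proves (3.7).

*Step 3. Conclusion.* Starting from $\tau$, wait until some scale is flat and then run a stage at the smallest such scale. When the stage ends, wait again, and continue in this way until $\tau^+$.

By (3.6), the expected waiting time is at most $\rho''/(\mu s)$ times the expected increase of $H$ during the waiting periods. Every stage but the last raises $H$ by at least its own value of $\ell$, and $H(\tau^+)-H(\tau)\le M+1$. Together with (3.7) this gives

$$E\{\tau^+-\tau\mid\mathcal F_\tau\}\le\frac{\rho''}{\mu s}\,(M+1+qb_J).$$

Now (3.3) follows by taking $M$ large. $\square$

## 4. Proof of Theorem 1.

Fix $\rho'\in(\rho_d^*,\mu)$ and take $M$, $L$ and $s_0$ from Proposition 4. Fix $\varepsilon,\gamma\in(0,1/2)$ such that

$$\rho'(1+\gamma)^2\le\mu(1-\varepsilon)^3. \tag{4.1}$$

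Let $T$ be a large time and $x\in\mathbb Z^d$ a target site. We use the height function

$$h(z)=-\big(|z-x|^2+(\log T)^5\big)^{1/2}.$$

Let $\zeta$ be the first time at which $\operatorname{dist}(x,B(t))\le(\log T)^3$. We consider values of $\sigma$ in $[\sigma_0,(\log T)^2]$, where first $\sigma_0$ and then $T$ is taken large.

We have $|\nabla h|\le1$, and the second derivatives of $h$ are $O((\log T)^{-5/2})$. Hence, for $1/(2\sigma)\le|\lambda|\le1/\sigma$,

$$\Delta e^{\lambda h}=\lambda^2e^{\lambda h}\big(|\nabla h|^2+o(1)\big), \tag{4.2}$$

where $o(1)$ tends to 0 uniformly as $\sigma_0,T\to\infty$. At distance at least $\frac12(\log T)^3$ from $x$ we also have $|\nabla h|=1-o(1)$.

The following quantity measures how far the recent motion lags behind speed $1/\sigma$:

$$R_\sigma(t)=\sup_{0\le a\le t}\big[a-\sigma(H(t)-H(t-a))\big].$$

It satisfies $R_\sigma(0)=0$ and, for $t'>t$,

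$$R_\sigma(t')\le\max\big\{R_\sigma(t)+t'-t-\sigma(H(t')-H(t)),\ t'-t\big\}. \tag{4.3}$$

LEMMA 5. *There is a $\theta>0$ such that, for large $\sigma_0$ and $T$, every $t<\zeta$ with $R_\sigma(t)\le\theta\sigma^2$ is $((1-\varepsilon)/\sigma,L)$-regular.*

PROOF. Condition (3.2) follows from the bounds on the derivatives of $h$.

For (3.1), put $\lambda=(1-\theta)/\sigma$. By (4.2), $\exp[-\lambda h(S_a)-\lambda a/\sigma]$ is a positive supermartingale. If $S_a\in B(t-a)$, then $h(S_a)\le H(t)-a/\sigma+\theta\sigma$. The maximal inequality and (2.1) therefore give

$$u(z,t)\ge1-\exp[-\lambda(h(z)-H(t)-\theta\sigma)]. \tag{4.4}$$

The finite set $\{0<h-H(t)<\sqrt\theta\,\sigma\}$ is vacant, and it lies at distance at least $\frac12(\log T)^3$ from $x$. On this set $u$ is superharmonic, and by (4.2) the function $\psi=e^{(h-H(t))/\sigma}-1$ is subharmonic.

On the part of the boundary where $h\le H(t)$ we have $\psi\le0\le u$. On the rest of the boundary, (4.4) gives

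$$\frac u\psi\ge\frac{1-\exp[-(1-\theta)(\sqrt\theta-\theta)]}{\exp[\sqrt\theta+1/\sigma]-1}\ge1-\varepsilon,$$

provided $\theta$ is small and then $\sigma_0$ is large. By the maximum principle, $u\ge(1-\varepsilon)\psi\ge(1-\varepsilon)(h-H(t))/\sigma$ on the whole set. This contains (3.1) once $\sqrt\theta\,\sigma_0>L$. $\square$

Put $\sigma_j=(1+\gamma)^j\sigma_0$ and $w_j=\theta\sigma_j^2/32$. Let $j^*$ be the largest $j$ with $\sigma_j\le(\log T)^2$. For $0\le j\le j^*$, a *$j$-block* is an interval $[iw_j,(i+1)w_j]\subset[0,T]$ with $i$ an integer.

A $j$-block is *ready* if $R_{\sigma_j}\le16w_j$ at its left endpoint. A ready $j$-block is *good* if $H$ increases over it by at least $(1+\gamma)^2w_j/\sigma_j$. It is *bad* if it is not good and ends before $\zeta$.

LEMMA 6. *Given the past at its left endpoint, a $j$-block is bad with probability at most $e^{-c\sigma_j}$.*

PROOF. Write $\sigma=\sigma_j$ and $w=w_j$, and suppose the block is ready. By (4.3), $R_\sigma\le17w$ throughout the block. By Lemma 5, all its times before $\zeta$ are $((1-\varepsilon)/\sigma,L)$-regular.

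Apply Proposition 4 repeatedly, starting from the left endpoint, and let $\xi_1,\xi_2,\dots$ be the successive durations. Their conditional means are at most

$$\bar\xi=\frac{\rho'M\sigma}{\mu(1-\varepsilon)}.$$

Restarting the proposition at intervals of length $2\bar\xi$ shows that $\xi_i>2k\bar\xi$ has conditional probability at most $2^{-k}$.

Let $k_0=\lceil(1+\gamma)^2w/(M\sigma)\rceil$, which is of order $\sigma$. By (4.1), $k_0\bar\xi\le(1-\varepsilon)w$ for large $\sigma_0$. Chernoff's bound therefore gives

$$P\{\xi_1+\dots+\xi_{k_0}\ge w\}\le e^{-c\sigma}.$$

If the sum is less than $w$ and the block ends before $\zeta$, then $H$ has increased by at least $k_0M$, so the block is good. $\square$

PROOF OF THEOREM 1. Let $Y_j$ be the number of bad $j$-blocks. By Lemma 6, $E2^{Y_j}\le\exp[e^{-c\sigma_j}T/w_0]$. Hence, outside an event of probability at most $\exp[-c(\log T)^2]$,

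$$Y_{j^*}=0\qquad\text{and}\qquad Y_j\le2e^{-c\sigma_j}\frac{T}{w_0}+(\log T)^2\quad\text{for all }j<j^*. \tag{4.5}$$

Assume that (4.5) holds and that $\zeta>T$. Let $Z_j$ be the number of $j$-blocks which are not good.

By (4.3), if a good $j^*$-block starts with $R_{\sigma_{j^*}}\le w_{j^*}$, then it also ends with this bound. Since $Y_{j^*}=0$, induction over the blocks gives $Z_{j^*}=0$.

Now let $1\le j\le j^*$, and follow the quantity $(R_{\sigma_{j-1}}-w_j)^+$ along the endpoints of the $j$-blocks. It starts at 0. By (4.3), a good block lowers it by at least $\gamma w_j$ or brings it to 0. Any other block raises it by at most $w_j$. So at most $(1+1/\gamma)Z_j$ of the $j$-blocks start with $R_{\sigma_{j-1}}\ge(1+\gamma)w_j$.

Throughout each of the other $j$-blocks we have $R_{\sigma_{j-1}}\le3w_j\le16w_{j-1}$. Every $(j-1)$-block which starts there is therefore ready. An interval of length $w_j$ contains the left endpoints of at most four $(j-1)$-blocks. Allowing for the incomplete interval at the end of $[0,T]$, we obtain

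$$Z_{j-1}\le Y_{j-1}+4+C_4Z_j,\qquad C_4=4+4/\gamma.$$

We iterate this and use (4.5). Since $C_4^{j^*}$ is at most a power of $\log T$,

$$Z_0\le\frac{2T}{w_0}\sum_{j\ge0}C_4^je^{-c\sigma_j}+o(T).$$

Choose $\sigma_0$ so large that the sum is at most $1/8$. For large $T$, at least $T/(2w_0)$ of the $0$-blocks are then good, and so

$$H(T)-H(0)\ge T/(2\sigma_0). \tag{4.6}$$

But $H(T)-H(0)\le|x|$ by the definition of $h$. Take $C_2=1/(4\sigma_0\sqrt d)$. Then (4.6) is impossible for $x\in\mathcal C(C_2T)$, so that

$$P\{\zeta>T\}\le\exp[-c(\log T)^2].$$

Summing over $x$ gives (1.2). The almost sure statement follows from the Borel–Cantelli lemma and the monotonicity of $B(t)$. $\square$

## 5. Linear growth on a cylinder.

From now on the graph is $\mathbb Z\times G$, $h$ is the first coordinate and $\rho=\rho(G)$. The height of $S$ is a walk $X$ which jumps in each direction at rate 1. It is independent of the $G$-coordinate.

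A finite component of the complement of $B(t)$ has no influence on the infinite component. We therefore include such holes in $B(t)$ as soon as they form, set $u=0$ on them, and reserve the word "addition" for additions of sites of the infinite component. We do the same for DLA. This does not change $H$, and the rates in Lemma 1 and the statements of Lemmas 2 and 3 remain valid.

Call the infected set *level* if its top layer is full, so that it equals $\{h\le H\}$. A *cycle* runs from one time at which the set becomes level to the next, the first cycle starting at time 0. For the $i$th cycle, let $g_i\ge1$ be the increase in height and $\nu_i\le Ng_i$ the number of additions. Let $\Lambda_i$ be the integral over the cycle of the total addition rate $\mu\sum_{z\notin B}nu$.

LEMMA 7. *All cycles are finite a.s. Given the past, $g_i$, $\nu_i$ and $\Lambda_i$ have uniformly exponential tails, and $\Lambda_i$ and $\nu_i$ have the same conditional mean.*

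PROOF. By (2.1), a site above the top layer has $u\ge c(1+t)^{-1/2}$. So the integrated rate at which $H$ increases diverges, and $H(t)\to\infty$.

If the top layer is not full, it contains a vacant site adjacent to $B$. By (2.2), the value of $u$ at this site is at least $c$ times the maximum of $u$ on the next layer. So the rate of additions to the top layer is at least $c$ times the rate at which $H$ increases. From any state, the top layer is therefore completed before $H$ increases with probability at least $c^{N}$. This gives the tails of $g_i$ and $\nu_i$.

Finally, the integrated rates between successive additions are i.i.d. standard exponential variables. This gives the assertions about $\Lambda_i$. $\square$

The same argument applies to DLA. There, each walker has probability at least $c$ of being added to an incomplete top layer, so the expected number of walkers until the set is level is bounded uniformly in the initial set. The cycles of DLA are i.i.d. Write $\bar\nu$ and $\bar g$ for the means of their two variables. The renewal theorem gives (1.3) with

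$$\rho=\bar\nu/(N\bar g). \tag{5.1}$$

It also shows that DLA started from any set containing $\{h\le k\}$ reaches height $k+M$ after an expected number of at most $\rho NM+o(M)$ additions, uniformly in that set.

LEMMA 8. *For every $M$ and $\varepsilon>0$, all large $L$ have the following property. Suppose that at a stopping time, for some $k$ determined by the past,*

$$\{h\le k\}\subset B\subset\{h<k+M\}\qquad\text{and}\qquad\mu\sum_{k\le h(z)<k+L}u(z)\le\varepsilon.$$

*Then the conditional law of the sequence of additions until $H=k+M$ is within total variation distance $2\varepsilon$ of the corresponding law for DLA.*

PROOF. Apply Lemma 3(b) with $D=\{k\le h<k+L\}$. There are at most $NM$ additions to consider. It therefore suffices to show that any law proportional to $n(z)f(z)$, with $f$ as in that lemma, is within $\varepsilon/(NM)$ of the law of the next DLA site.

Express $f$ through its values on layer $k+L$, and use the symmetry of the Green function of $D\setminus B$. This represents our law as a mixture of the attachment laws of walks which start on layer $k+L-1$ and are conditioned to attach before they reach layer $k+L$.

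Such a walk must first reach layer $k+M$. As $L\to\infty$, the time this takes tends to infinity in probability. Since the two coordinates are independent, the point of arrival becomes uniform. From there the walk reaches layer $k+L$ before attaching with probability at most $M/L$. The conditioning is therefore negligible as $L\to\infty$. $\square$

PROOF OF THEOREM 2. Fix $\rho'\in(\rho,\mu)$. We show that Proposition 4 holds on the cylinder, where now a time is regular if (3.1) holds. All waiting times below are stopped at $\tau^+$.

First wait until the set is level, say at height $k$. By (3.1), $H$ increases at rate at least $\mu s$. By the proof of Lemma 7, this wait has mean at most $C/s$, with $C$ independent of $M$ and $L$.

Next wait until $\mu\sum_{k\le h<k+L}u\le\varepsilon$. By Lemma 3(a), the mean of this wait is bounded independently of $s$.

After that, by Lemma 8, the expected number of additions until $H=k+M$ is at most $(\rho+2\varepsilon)NM+o(M)$. Meanwhile (3.1) gives $u\ge s(L-M)$ on layer $k+L$. A walk from layer $k+L-1$ attaches before it reaches layer $k+L$ with probability at least $1/L$. By (2.2) and the symmetry of the Green function, the total addition rate is thus at least $\mu Ns(1-M/L)$.

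Altogether,

$$E\{\tau^+-\tau\mid\mathcal F_\tau\}\le\frac Cs+C'+\frac{(\rho+2\varepsilon)M+o(M)}{\mu s(1-M/L)},$$

where $C'$ does not depend on $s$. Choosing $\varepsilon$, $M$, $L$ and $s_0$ in this order gives (3.3).

Section 4 now applies with the present $h$ and with $\zeta=\infty$. Indeed, (4.2) holds with $|\nabla h|=1$, and the set used in the proof of Lemma 5 is again finite. So (4.6) holds outside an event of probability $\exp[-c(\log T)^2]$, and the Borel–Cantelli lemma completes the proof. $\square$

## 6. Proof of Theorem 3.

Let $\eta(t)$ be the maximum of $u(\cdot,t)$ on layer $H(t)+1$. If the set is level and $\eta$ is small, then by (2.2) $u$ is small on any fixed number of layers above it. Lemmas 7 and 8 therefore show that, given the past, and uniformly as the value of $\eta$ at the start of the cycle tends to 0,

$$E\Lambda_i\to\bar\nu\qquad\text{and}\qquad Eg_i\to\bar g. \tag{6.1}$$

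Let

$$V(t)=\sum_{h(z)\ge1}[1-u(z,t)]$$

be the total mass killed by time $t$. Between additions, $V$ increases at rate $\sum_{z\notin B}nu$. At an addition, it increases by the sum of $u$ over the new sites of $B$.

By (2.2), the layer averages of $u$ above a level set form a concave sequence. So at the start of a cycle, the average on the $k$th layer above the set is at most $k\eta$. Since $u$ decreases in time,

$$0\le(\text{increase of }V\text{ over the }i\text{th cycle})-\Lambda_i/\mu\le N\eta g_i^2, \tag{6.2}$$

with $\eta$ evaluated at the start of the cycle.

If the set is level at time $t'$, any mass killed during $(t',t]$ starts above $H(t')$ and reaches height $H(t)$ or below. Hence

$$V(t)-V(t')\le N\Big[H(t)-H(t')+E\max_{a\le t-t'}(X_0-X_a)\Big]\le N\big[H(t)-H(t')+3\sqrt{t-t'}\big]. \tag{6.3}$$

Below, $X$ starts at 0. We write $H^-(t)$ for the height of the highest full layer at time $t$.

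LEMMA 9. *If $\mu<\rho$, then a.s. the value of $\eta$ at the start of the $i$th cycle tends to 0 as $i\to\infty$.*

PROOF. Fix $\rho_1\in(\mu,\rho)$. By (5.1), (6.1) and Lemma 7, there are $\delta,\beta>0$ such that every cycle which starts with $\eta\le\delta$ satisfies, given the past,

$$E\exp[-\beta(\Lambda_i-\rho_1Ng_i)]\le1. \tag{6.4}$$

At a time when the set is level we begin a *trial*. We first ask that there be no addition during a long time $T_0$. This has probability at least $e^{-\mu NT_0}$. Let $t_0$ be the end of this pause, and let $t_1<t_2<\cdots$ be the ends of the subsequent cycles. Renumber these cycles from 1, counting the first from $t_0$. By (2.1), $\eta(t_0)\le\delta$ if $T_0$ is large.

Let $\chi$ be the first $j$ with $\eta(t_j)>\delta$. By (6.4), Lemma 7 and a union bound, there is a $K_1$, independent of $T_0$, such that with conditional probability at least $1/2$,

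$$\sum_{i<k\le j}(\Lambda_k-\rho_1Ng_k)\ge-K_1\log(j+1)\quad\text{and}\quad g_j\le K_1\log(j+1) \tag{6.5}$$

for all finite $j\le\chi$ and all $0\le i<j$. The trial succeeds if the pause occurs and (6.5) holds.

Assume it succeeds. Since $\rho_1>\mu$, the bounds (6.2), (6.3) and (6.5) give

$$H(t_j)-H(t_i)\le K_2\big[\sqrt{t_j-t_i}+\log(j+1)\big],\qquad 0\le i<j\le\chi. \tag{6.6}$$

Put $T_j=T_0+t_j-t_0$. By (6.5) and (6.6),

$$H(t_j)-H^-(t_j-a)\le K_3\big[\sqrt a+\log(j+1)\big]\qquad\text{for }0\le a\le T_j.$$

Here $K_2$ and $K_3$ do not depend on $T_0$. It follows from (2.1) that

$$\eta(t_j)\le P\big\{X_a\ge-K_3[\sqrt a+\log(j+1)]\text{ for all }a\le T_j\big\}. \tag{6.7}$$

Brownian motion a.s. crosses every curve of the form $-K(\sqrt a+1)$. By Donsker's theorem, the right-hand side of (6.7) therefore tends to 0, uniformly in $j\ge1$, as $\sqrt{T_j}/\log(j+1)\to\infty$.

Since each cycle raises $H$, (6.6) with $i=0$ gives

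$$\sqrt{T_j}\ge\max\big\{\sqrt{T_0},\ j/K_2-\log(j+1)\big\}.$$

For a large enough $T_0$ we conclude that $\eta(t_j)\le\delta$ for every finite $j\le\chi$. Hence $\chi=\infty$, and then (6.7) shows that $\eta(t_j)\to0$.

The failure of a trial is detected at a stopping time. We then begin a new trial the next time the set is level. Each trial succeeds with conditional probability at least $\frac12e^{-\mu NT_0}$, so a.s. one of them does. $\square$

PROOF OF THEOREM 3. By Lemmas 7 and 9, (6.1) and the strong law for martingale differences, a.s.

$$\frac1k\sum_{i\le k}\Lambda_i\to\bar\nu,\qquad\frac1k\sum_{i\le k}g_i\to\bar g,\qquad\sum_{i\le k}g_i^2=O(k),\qquad g_k=O(\log k).$$

Together with (5.1), (6.2) and the monotonicity of $V$ and $H$, this gives

$$\frac{V(t)}{NH(t)}\to\frac\rho\mu\qquad\text{and}\qquad\sup_{a\le t}\,[H(a)-H^-(a)]=o(H(t)). \tag{6.8}$$

For a function $f$, define

$$\mathcal Mf(t)=E\sup_{a\le t}\,[f(a)-X_a],$$

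where the expectation is over $X$ only. A walker is killed if it reaches height $H^-$, and only if it reaches height $H$. Summing over its starting point gives $N\mathcal MH^-\le V\le N\mathcal MH$. So by (6.8),

$$H(t)=\frac\mu\rho\,\mathcal MH(t)+o(H(t)). \tag{6.9}$$

This is a discrete form of the probabilistic formulation of the supercooled Stefan problem; compare [5, 6].

We now evaluate $\mathcal M$ on $f(t)=\alpha\sqrt t$. Put $\Psi(x)=\int_x^\infty e^{-y^2/4}\,dy$. The function $1-\Psi(x/\sqrt t)/\Psi(\alpha)$ solves $\partial_t=\partial_x^2$ on $\{x>\alpha\sqrt t\}$, with initial value 1 and boundary value 0. It is therefore the surviving density of Brownian particles killed on this curve. By Donsker's theorem and uniform integrability, $\mathcal Mf(t)/\sqrt t$ converges to the Brownian mass killed by time 1, which equals

$$\alpha+\int_\alpha^\infty\frac{\Psi(x)}{\Psi(\alpha)}\,dx=\frac{2e^{-\alpha^2/4}}{\Psi(\alpha)}=\alpha\Big(\int_0^\infty e^{-y-y^2/\alpha^2}dy\Big)^{-1}.$$

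The integral in (1.4) increases continuously from 0 to 1 with $\alpha$, so (1.4) has a unique solution. For this $\alpha$,

$$f(t)=\frac\mu\rho\,\mathcal Mf(t)+o(\sqrt t). \tag{6.10}$$

Let $e(t)=\sup_{a\le t}|H(a)-f(a)|$. Then $|\mathcal MH(t)-\mathcal Mf(t)|\le e(t)$ and $H(t)\le f(t)+e(t)$. Subtracting (6.10) from (6.9), we find that for every $\varepsilon>0$ there is an a.s. finite $C_\varepsilon$ such that

$$e(t)\le\Big(\frac\mu\rho+\varepsilon\Big)e(t)+\varepsilon\sqrt t+C_\varepsilon\qquad\text{for all }t.$$

Since $\mu<\rho$, it follows that $e(t)=o(\sqrt t)$. $\square$
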